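\documentclass[10pt]{amsart}
\usepackage{times,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\,{\rm d}}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\TT}{\mathbb T}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\curlG}{\operatorname{curl}_\Gamma}
\newcommand{\divG}{\operatorname{div}_\Gamma}
\newcommand{\rotG}{\operatorname{rot}_\Gamma}
\newcommand{\gradG}{\nabla_\Gamma}

\begin{document}
\title[Optimal ABEM for the Electric Field Integral Equation]{Convergence and Optimality of Adaptive Boundary Element Methods for the Electric Field Integral Equation: without a fine initial mesh}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We analyze the standard adaptive boundary element method for the electric field integral equation on polyhedral obstacles and screens, with Raviart--Thomas elements of any fixed degree. A discrete regular decomposition shows that the Galerkin method is orthogonal up to a compact defect that does not depend on the mesh. Combined with the sign of the radiated power, this gives uniform stability on all shape regular meshes, however coarse. We then prove that the adaptive method contracts after a bounded number of steps and converges at the optimal rate for every D\"orfler parameter in $(0,1)$. For small parameters it is instance optimal. No fine initial mesh, uniform refinement or additional marking is needed.
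\end{abstract}

\maketitle

\section{Introduction}

We prove in this paper that the standard adaptive boundary element method (ABEM) for the electric field integral equation (EFIE) converges at the optimal rate, starting from an arbitrarily coarse mesh. The EFIE describes the scattering of an electromagnetic wave by a perfect conductor. Its Galerkin discretization is the method of moments of computational electromagnetics~\cite{RWG}.

Let $\Sigma\subset\mathbb R^3$ be the surface of a polyhedron or a polyhedral screen. Let $\kappa>0$ be the wave number, $V$ the Helmholtz single layer operator, and $X$ the space of currents in $H^{-1/2}(\divG)$ supported in $\Sigma$. Given an incident field $f$, the EFIE asks for $u\in X$ with
\begin{equation}\label{efie}
a(u,v):=\langle V\divG u,\divG v\rangle-\kappa^2\langle Vu,v\rangle=\langle f,v\rangle\qquad\forall\, v\in X.
\end{equation}
If $X_\T\subset X$ is the Raviart--Thomas space on a triangulation $\T$ of $\Sigma$, the discrete current $u_\T\in X_\T$ is defined by
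\begin{equation}\label{galerkin}
a(u_\T,v)=\langle f,v\rangle\qquad\forall\, v\in X_\T.
\end{equation}
Section 2 contains the precise setting.

Currents and charges are singular at the edges and corners of the conductor, and uniform refinement converges slowly. One therefore uses the loop
\begin{equation}\label{loop}
\text{SOLVE}\rightarrow\text{ESTIMATE}\rightarrow\text{MARK}\rightarrow\text{REFINE},
\end{equation}
which produces meshes $\T_\ell$, solutions $u_\ell$ and error estimators $\eta_\ell$. We take the residual estimator introduced for the EFIE by Nochetto and Stamm~\cite{NS}, and the bulk marking of D\"orfler~\cite{Dorfler} with parameter $\theta$.

For finite elements, optimal rates of \eqref{loop} were proved by Stevenson~\cite{Stevenson07} and by Casc\'on, Kreuzer, Nochetto, and Siebert~\cite{CKNS}; see~\cite{CFPP} for an axiomatic account. These results need a small $\theta$. Diening and Storn~\cite{DS} recently removed that restriction for the Poisson problem. Instance optimality was obtained by Diening, Kreuzer, and Stevenson~\cite{DKS} for a modified maximum marking. For boundary elements, optimal rates are due to Feischl, Karkulik, Melenk, and Praetorius~\cite{FKMP} and to Gantumur~\cite{Gantumur} in the coercive case. Bespalov, Betcke, Haberl, and Praetorius~\cite{BBHP} extended them to the Helmholtz equation, which is a compact perturbation of a coercive problem. For the EFIE we know of no proof that \eqref{loop} converges, with or without rates.

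The difficulty is that $a$ is not a compact perturbation of a coercive form: it has opposite signs on two infinite dimensional subspaces. The stability theory of \eqref{galerkin}, developed in~\cite{Bendali,HS,BC,BH}, assumes that the largest triangle is smaller than an unknown threshold, and an adaptive method need not refine its largest triangles. Moreover, the energy norm is nonlocal and of negative order, which complicates the localized upper bound needed for optimality.

Our approach follows an idea of Chen and Wu~\cite{CW} for the mixed Hodge Laplacian. They test the error equation with the components of a discrete Hodge decomposition and find an orthogonality whose defect is controlled through a compactly embedded space. Instead of making this defect small by a fine initial mesh, they show that it becomes small after a bounded number of steps, and they prove contraction along a subsequence. To do so they add a second marking, which prevented them from proving optimality. We carry this strategy over to the EFIE and obtain the smallness without changing the algorithm.

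Our first contribution is unconditional stability. To each $v\in X_\T$ we assign a test function $v^\sharp\in X_\T$ such that
\begin{equation}\label{keyintro}
|a(e,v^\sharp)-(e,v)_X|\le C\|e\|_X\,|v|_*\qquad\forall\, e\in X,
\end{equation}
where $|\cdot|_*$ is a fixed norm in which the unit ball of $X$ is precompact. Changing the sign of one component of $v$ is the classical device of~\cite{HS,BC,BH}, but no power of the mesh size appears in \eqref{keyintro}. We absorb $|v|_*$ by the radiated power $-\operatorname{Im}a(v,v)$, as is done for scalar single layer operators in inverse scattering~\cite{KG}. It follows that \eqref{galerkin} is uniformly quasi-optimal on \emph{every} shape regular mesh (Theorem~\ref{th:stab}).

Our second contribution is linear convergence. By \eqref{keyintro} and the pigeonhole principle, every sufficiently long chain of nested Galerkin solutions contains an almost orthogonal subsequence. We deduce that there is a fixed $m$ with
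$$
\eta_{\ell+m}\le\tfrac12\eta_\ell,\qquad \|u-u_\ell\|_X\le C\eta_\ell\qquad\text{for all }\ell\ge0
$$
(Theorem~\ref{th:conv}). Once Theorem~\ref{th:stab} is known, Feischl's quasi-orthogonality for inf-sup stable problems~\cite{Feischl} would be an alternative to our subsequence argument.

Our third contribution is optimality. For every $\theta\in(0,1)$ the method attains every algebraic rate that the estimator can attain on bisection meshes (Theorem~\ref{th:rate}). For small $\theta$ it is instance optimal (Theorem~\ref{th:inst}). Both results rest on an estimate for the common coarsening of two meshes, modeled on the lower diamond estimate of~\cite{DKS}. For large $\theta$ we show, as in~\cite{DS}, that the estimator concentrates on few triangles. The proof in~\cite{DS} uses fractional stability of the Ritz projection. Ours applies the contraction argument a second time, to an auxiliary chain of meshes.

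The results have some limits. The constants depend on $\kappa$ and come partly from compactness, so they are not explicit. As is usual for ABEM, optimality is measured by the estimator; see Remark~\ref{re:class}. Integrals and linear systems are assumed to be evaluated and solved exactly, and anisotropic refinement is not considered.

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on the geometry, on $\kappa$, on the polynomial degree and on a lower bound for the angles of the meshes. In Sections 5 and 6 constants may also depend on the initial mesh, the marking parameters and the rate $s$. They never depend on $f$.

Section 2 introduces the equation, the spaces and two decompositions. Section 3 proves stability and quasi-orthogonality, and Section 4 treats the estimator. Convergence is proved in Section 5 and optimality in Section 6. Section 7 describes two examples.

\section{Preliminaries}

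\subsection{Trace Spaces and the Regular Decomposition}

Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz polyhedron with connected boundary $\Gamma$ and outer normal $n$. Either $\Sigma=\Gamma$, or $\Sigma\ne\Gamma$ is the closure of a connected polygonal Lipschitz subdomain of $\Gamma$. In the second case we call $\Sigma$ a screen. In the first, $\partial\Sigma=\emptyset$.

Functions are complex valued, and $\langle\cdot,\cdot\rangle$ extends the inner product of $L^2(\Gamma)$. The norms of $H^s(\Gamma)$, $|s|\le1$, and of $L^2(\omega)$ are $\|\cdot\|_s$ and $\|\cdot\|_\omega$, taken componentwise for vectors. We put $\widetilde H^{1/2}(\Sigma)=\{\varphi\in H^{1/2}(\Gamma):\varphi=0\text{ on }\Gamma\setminus\Sigma\}$.

The range of the trace $E\mapsto E\times n$ on $H(\curl;\Omega)$ is the space $H^{-1/2}(\divG,\Gamma)$. It is a Hilbert subspace of $H^{-1/2}(\Gamma)^3$ under the norm $(\|v\|_{-1/2}^2+\|\divG v\|_{-1/2}^2)^{1/2}$, and it contains all tangential $L^2$ fields with $\divG v\in L^2(\Gamma)$~\cite{BCS}. We set
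$$
X=\{v\in H^{-1/2}(\divG,\Gamma):\operatorname{supp}v\subset\Sigma\}.
$$
Let $\curlG\varphi=\gradG\varphi\times n$ and $\rotG g=\divG(g\times n)$. The operator $\curlG$ is bounded from $\widetilde H^{1/2}(\Sigma)$ to $X$, and $\divG\curlG=0$. For $g\in H^1(\Gamma)^3$ we have $|\rotG g|\lesssim|\gradG g|$. Integration by parts reads
\begin{equation}\label{ibp}
\langle\chi,\divG v\rangle=-\langle\gradG\chi,v\rangle,\qquad \langle g,\curlG\varphi\rangle=\langle\rotG g,\varphi\rangle
\end{equation}
for $\chi\in H^1(\Gamma)$, $v\in X\cap L^2(\Gamma)^3$, $g\in H^1(\Gamma)^3$ and $\varphi\in H^{1/2}(\Gamma)$.

We use the following result from~\cite{HP,PS}. Every $E\in H(\curl;\Omega)$ whose tangential trace vanishes on $\Gamma\setminus\Sigma$ can be written as $E=Z+\nabla\Phi$, where $Z\in H^1(\Omega)^3$ and $\Phi\in H^1(\Omega)$ vanish on $\Gamma\setminus\Sigma$ and depend linearly and continuously on $E$. Applying this to a bounded linear extension of $v\in X$ and taking traces, we obtain the next lemma.

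\begin{lemma}[Regular Decomposition]\label{lem:reg}
There are bounded linear maps $v\mapsto W_v\in\widetilde H^{1/2}(\Sigma)^3$ and $v\mapsto\varphi_v\in\widetilde H^{1/2}(\Sigma)$ on $X$ such that $v=W_v\times n+\curlG\varphi_v$.
\end{lemma}

The weak norm in \eqref{keyintro} is
\begin{equation}\label{weak}
|v|_*=\|v\|_{-1}+\|\divG v\|_{-1}+\|W_v\|_{L^3(\Gamma)}.
\end{equation}
The embeddings $H^{-1/2}(\Gamma)\subset H^{-1}(\Gamma)$ and $H^{1/2}(\Gamma)\subset L^3(\Gamma)$ are compact. Hence bounded subsets of $X$ are totally bounded for $|\cdot|_*$, and $|v_j|_*\to0$ whenever $v_j\rightharpoonup0$ in $X$.

\subsection{The Electric Field Integral Equation}

Let $S$ be the single layer potential on $\Gamma$ with kernel $e^{i\kappa|x-y|}/(4\pi|x-y|)$, and let $V$ be its trace. Write $S_0$ and $V_0$ for the case $\kappa=0$. The maps $S:H^{-1/2}(\Gamma)\to H^1_{\rm loc}(\mathbb R^3)$, $V:H^{-1/2}(\Gamma)\to H^{1/2}(\Gamma)$ and $V:L^2(\Gamma)\to H^1(\Gamma)$ are bounded, and $V_0$ is Hermitian and $H^{-1/2}(\Gamma)$-elliptic~\cite{McLean}. We can therefore equip $X$ with the equivalent inner product
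$$
(v,w)_X=\langle V_0\divG v,\divG w\rangle+\kappa^2\langle V_0v,w\rangle
$$
and its norm $\|\cdot\|_X$. Since $-\Delta(S-S_0)\psi=\kappa^2S\psi\in H^1_{\rm loc}(\mathbb R^3)$, the function $(S-S_0)\psi$ lies in $H^3_{\rm loc}(\mathbb R^3)\subset C^1(\mathbb R^3)$. Thus
\begin{equation}\label{smooth}
\|(V-V_0)\psi\|_1\lesssim\|\psi\|_{-1/2}.
\end{equation}

We assume $f\in H^1(\Gamma)^3$, together with the usual condition for \eqref{efie} to be well posed.

\medskip
\noindent({\bf A}) If $\Sigma=\Gamma$, then $\kappa^2$ is not an eigenvalue of $\curl\curl$ in $H_0(\curl;\Omega)$.
\medskip

\begin{lemma}[Radiation]\label{lem:rad}
For every $\epsilon>0$ there is a constant $C_\epsilon$ such that
$$
|v|_*\le\epsilon\|v\|_X+C_\epsilon|a(v,v)|^{1/2}\qquad\forall\, v\in X.
$$
\end{lemma}
\begin{proof}
Let $\hat v$ be the Fourier transform of $v$, regarded as a compactly supported distribution in $\mathbb R^3$. The transform of $\divG v$ is $i\xi\cdot\hat v(\xi)$. The imaginary part of the kernel of $V$ equals $\frac{\kappa}{16\pi^2}\int_{\mathbb S^2}e^{i\kappa\omega\cdot(x-y)}\dd\omega$. Consequently
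$$
-\operatorname{Im}a(v,v)=\|Fv\|_{L^2(\mathbb S^2)}^2,\qquad (Fv)(\omega):=\frac{\kappa^{3/2}}{4\pi}\,\omega\times\hat v(\kappa\omega).
$$

We show that the bounded operator $F$ is injective. The field $E=\kappa^2Sv+\nabla S\divG v$ belongs to $H_{\rm loc}(\curl;\mathbb R^3)$ and satisfies $\curl\curl E-\kappa^2E=\kappa^2v$ in the sense of distributions. Outside $\Sigma$ its components are radiating solutions of the Helmholtz equation, and its far field is a multiple of $\omega\times Fv$. If $Fv=0$, Rellich's lemma and analyticity give $E=0$ in the unbounded component of $\mathbb R^3\setminus\Sigma$. For a screen this component is all of $\mathbb R^3\setminus\Sigma$. For $\Sigma=\Gamma$ we get $E|_\Omega\in H_0(\curl;\Omega)$, so $E=0$ in $\Omega$ by ({\bf A}). In both cases $E=0$ almost everywhere, and hence $v=0$.

If the lemma were false, there would be $v_j$ with $\|v_j\|_X=1$ and $|v_j|_*>\epsilon+j\|Fv_j\|_{L^2(\mathbb S^2)}$. Then $Fv_j\to0$, so every weak limit point of $(v_j)$ is zero. This forces $|v_j|_*\to0$, a contradiction.
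\end{proof}

\subsection{Meshes and Boundary Element Spaces}

A mesh $\T$ is a conforming triangulation of $\Sigma$ by closed flat triangles. For $K\in\T$ let $h_K=|K|^{1/2}$, and let $\omega_K$ be the union of the triangles that meet $K$. The function $h_\T$ equals $h_K$ on $K$.

Fix $p\ge0$. The space $X_\T$ consists of the tangential fields that lie in the Raviart--Thomas space $RT_p(K)=\mathcal P_p^2+x\mathcal P_p$ on each $K$ and whose conormal component is continuous across interior edges and zero on $\partial\Sigma$. The space $Y_\T$ consists of the continuous piecewise polynomials of degree $p+1$ that vanish on $\partial\Sigma$. After extension by zero, $\curlG Y_\T\subset X_\T\subset X$.

We write $\T\preceq\T'$ if $\T'$ refines $\T$; then $X_\T\subset X_{\T'}$. It is convenient to allow the symbol $\T'=\infty$, with the conventions
$$
X_\infty=X,\qquad u_\infty=u,\qquad \T\preceq\infty,\qquad \T\cap\infty=\emptyset,\qquad \T\setminus\infty=\T.
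$$

Fix an initial mesh $\T_0$ of any size, with reference edges matched as in~\cite{BDD}. Let $\TT$ be the set of meshes obtained from it by newest vertex bisection. Their angles are uniformly bounded below. For $\T\in\TT$ let $B(\T)$ be the set of triangles bisected in producing $\T$, so that $\#\T=\#\T_0+\#B(\T)$. We need three facts.

First, for $\T,\T'\in\TT$ there are meshes $\T\vee\T'$ and $\T\wedge\T'$ in $\TT$ whose sets of bisected triangles are $B(\T)\cup B(\T')$ and $B(\T)\cap B(\T')$. The former is the overlay~\cite{Stevenson07,CKNS}. For the latter, each triangle of $\T\wedge\T'$ belongs to $\T$ or to $\T'$, and each of its vertices is a vertex of both meshes, so there are no hanging nodes.

Second, bisecting every triangle and then both of its children halves every edge. This \emph{uniform refinement} is therefore in $\TT$, and it has $4\#\T$ triangles.

Third, if $\T_{j+1}$ is the coarsest refinement of $\T_j$ in $\TT$ in which all triangles of $\M_j\subset\T_j$ are bisected, then
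\begin{equation}\label{closure}
\#\T_\ell-\#\T_0\le C_{\rm cl}\sum_{j<\ell}\#\M_j
\end{equation}
with $C_{\rm cl}$ depending only on $\T_0$; see~\cite{BDD,Stevenson08}, and~\cite{FKMP} for its use on surfaces.

\subsection{A Discrete Regular Decomposition}

The next lemma is a surface version of the decomposition of Hiptmair and Xu~\cite{HX}; see also~\cite{HS}. It plays the role of the lifting lemma in~\cite{CW}. Its first estimate is what replaces the smallness of the mesh size.

\begin{lemma}[Discrete Regular Decomposition]\label{lem:dreg}
Let $\T$ be a mesh. Every $v\in X_\T$ can be written as $v=w_\T+\curlG\varphi_\T$ with $w_\T\in X_\T$ and $\varphi_\T\in Y_\T$, where
\begin{gather}
\|w_\T\|_\Sigma\lesssim\|W_v\|_{L^3(\Gamma)},\label{dreg1}\\
\|h_\T^{-1/2}(w_\T-W_v\times n)\|_\Sigma+\|\varphi_\T\|_{1/2}\lesssim\|v\|_X.\label{dreg2}
\end{gather}
\end{lemma}
\begin{proof}
Write $W=W_v$ and $\varphi=\varphi_v$. Since $\curlG\varphi=v-W\times n\in L^3$, we have $\varphi|_K\in W^{1,3}(K)\subset C(K)$ for each $K$. A function in $H^{1/2}(\Gamma)$ cannot jump across an edge. Thus $\varphi$ is continuous and vanishes on $\partial\Sigma$. Let $\varphi_\T\in Y_\T$ be its Lagrange interpolant, and put $w_\T=v-\curlG\varphi_\T$. Then
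$$
w_\T-W\times n=\curlG(\varphi-\varphi_\T).
$$

Fix $K\in\T$ and $c\in\mathbb C^3$. On $K$ the divergence of $(W-c)\times n$ is the polynomial $\divG v$. Testing with this polynomial times the cubic bubble of $K$ gives
$$
h_K\|\divG v\|_{L^3(K)}\lesssim\|W-c\|_{L^3(K)}.
$$
The kernel of $\divG$ in $RT_p(K)$ is $\curlG\mathcal P_{p+1}(K)$. By equivalence of norms and scaling, there is $q\in\mathcal P_{p+1}(K)$ with
$$
\|v-c\times n-\curlG q\|_{L^3(K)}\lesssim h_K\|\divG v\|_{L^3(K)}.
$$
Now $\curlG(\varphi-q)=(v-c\times n-\curlG q)-(W-c)\times n$. Lagrange interpolation reproduces $q$ and is stable in the seminorm of $W^{1,3}(K)$. Hence
\begin{equation}\label{local3}
\|\gradG(\varphi-\varphi_\T)\|_{L^3(K)}\lesssim\|W-c\|_{L^3(K)}.
\end{equation}

The choice $c=0$ gives \eqref{dreg1}. Because $\varphi-\varphi_\T$ vanishes at the vertices, it also gives $\|\varphi-\varphi_\T\|_1\lesssim\|W\|_{L^3(\Gamma)}$, and so $\|\varphi_\T\|_{1/2}\lesssim\|v\|_X$. Next let $c$ be the mean of $W$ on $K$. The scaled Sobolev inequality $\|W-c\|_{L^3(K)}\lesssim h_K^{1/6}|W|_{H^{1/2}(K)}$, H\"older's inequality and \eqref{local3} yield
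$$
\|w_\T-W\times n\|_K\lesssim h_K^{1/2}|W|_{H^{1/2}(K)}.
$$
Summation over $K$ completes the proof of \eqref{dreg2}.
\end{proof}

For $\T=\infty$ we put $w_\infty=W_v\times n$ and $\varphi_\infty=\varphi_v$.

\subsection{Quasi-interpolations}

Let $\T\preceq\T'$. We define two operators of Scott--Zhang type, both denoted by $J$, which map $L^2$ functions to $Y_\T$ and tangential $L^2$ fields to $X_\T$. For each degree of freedom not on $\partial\Sigma$, choose a triangle of $\T$ to which it belongs, and choose it in $\T\cap\T'$ if possible. Project the argument in $L^2$ onto the local polynomial space of that triangle, and evaluate the degree of freedom. The following properties are immediate.
\begin{itemize}
\item[(J1)] $\|J\psi\|_K\lesssim\|\psi\|_{\omega_K}$ for all $K\in\T$.
\item[(J2)] If $\psi\in Y_{\T'}$ or $\psi\in X_{\T'}$, then $J\psi=\psi$ on every $K\in\T\cap\T'$.
\item[(J3)] If $K\cap\partial\Sigma=\emptyset$, then $J$ reproduces on $K$ the constants and the fields $c\times n$, $c\in\mathbb C^3$.
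\end{itemize}
For (J3) note that the conormal component of $c\times n$ is the component of $c$ along the edge. It is therefore continuous, even across the edges of the polyhedron.

For $\psi\in H^{1/2}(\Gamma)$ put
$$
\nu_K(\psi)^2=\int_{\omega_K}\int_\Gamma\frac{|\psi(x)-\psi(y)|^2}{|x-y|^3}\dd y\dd x,\qquad\text{so that}\quad\sum_{K\in\T}\nu_K(\psi)^2\lesssim\|\psi\|_{1/2}^2.
$$
If $c$ is the mean of $\psi$ on $\omega_K$, Jensen's inequality gives $\|\psi-c\|_{\omega_K}\lesssim h_K^{1/2}\nu_K(\psi)$. If $K$ meets $\partial\Sigma$ and $\psi\in\widetilde H^{1/2}(\Sigma)$, the same holds with $c=0$, because the part of $\Gamma\setminus\Sigma$ within distance $h_K$ of $K$ has area $\gtrsim h_K^2$. With (J1) and (J3) we obtain, for $\varphi$ and the components of $W$ in $\widetilde H^{1/2}(\Sigma)$,
\begin{equation}\label{Japprox}
\|h_\T^{-1/2}(\varphi-J\varphi)\|_\Sigma\lesssim\|\varphi\|_{1/2},\qquad
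\|h_\T^{-1/2}(I-J)(W\times n)\|_\Sigma\lesssim\|W\|_{1/2}.
\end{equation}
The scalar operator is bounded in $L^2(\Sigma)$. By (J1), (J3) and the Poincar\'e and Friedrichs inequalities on $\omega_K$, it is also bounded in $H^1_0(\Sigma)$. Interpolation gives
\begin{equation}\label{Jstab}
\|J\varphi\|_{1/2}\lesssim\|\varphi\|_{1/2}\qquad\forall\,\varphi\in\widetilde H^{1/2}(\Sigma).
\end{equation}

The following localization is analogous to those used for edge elements and differential forms in~\cite{Zhong,Li}.

\begin{lemma}[Localized Decomposition]\label{lem:loc}
Let $\T$ be a mesh, $\T\preceq\T'$ and $v\in X_{\T'}$. There are $Pv\in X_\T$, $y\in X\cap L^2(\Gamma)^3$ and $\psi\in\widetilde H^{1/2}(\Sigma)$ such that
$$
v-Pv=y+\curlG\psi,\qquad \|h_\T^{-1/2}y\|_\Sigma+\|h_\T^{-1/2}\psi\|_\Sigma\lesssim\|v\|_X,
$$
and $y$ and $\psi$ vanish on every $K\in\T\cap\T'$. If $\T'$ is a mesh, then also $\|Pv\|_X\lesssim\|v\|_X$.
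\end{lemma}
\begin{proof}
Decompose $v=w+\curlG\varphi$ with $w=w_{\T'}$ and $\varphi=\varphi_{\T'}$, and let $W=W_v$. Since $\T'$ is finer than $\T$, \eqref{dreg2} implies
\begin{equation}\label{wW}
\|h_\T^{-1/2}(w-W\times n)\|_\Sigma+\|\varphi\|_{1/2}\lesssim\|v\|_X.
\end{equation}
This is trivial for $\T'=\infty$. Set $Pv=Jw+\curlG J\varphi$, $y=w-Jw$ and $\psi=\varphi-J\varphi$. The bounds for $y$ and $\psi$ follow from \eqref{Japprox}, \eqref{wW} and (J1). They vanish on $\T\cap\T'$ by (J2).

Now let $\T'$ be a mesh. By \eqref{Jstab}, (J1) and \eqref{dreg1} we have $\|\curlG J\varphi\|_X+\|Jw\|_\Sigma\lesssim\|v\|_X$. It remains to bound $\|\divG Jw\|_{-1/2}$. With $c$ the mean of $W$ on $\omega_K$, an inverse estimate gives
$$
h_K\|\divG Jw\|_K\lesssim\|Jw-c\times n\|_K\le\|y\|_K+\|w-W\times n\|_K+\|W-c\|_K.
$$
Hence $\|h_\T^{1/2}\divG Jw\|_\Sigma\lesssim\|v\|_X$.

Given $\chi\in H^{1/2}(\Gamma)$, let $\chi_\T$ be the continuous piecewise linear function on $\Sigma$ whose value at each vertex is the mean of $\chi$ on one adjacent triangle. The arguments for \eqref{Japprox} and \eqref{Jstab}, now without boundary conditions, and an inverse estimate show that
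$$
\|h_\T^{-1/2}(\chi-\chi_\T)\|_\Sigma+\|h_\T^{1/2}\gradG\chi_\T\|_\Sigma+\|\chi_\T\|_{H^{1/2}(\Sigma)}\lesssim\|\chi\|_{1/2}.
$$
Since $\divG Jw=\divG v-\divG y$, and $y\in X_{\T'}$ has no flux through $\partial\Sigma$,
$$
\int_\Sigma\chi\divG Jw=\int_\Sigma(\chi-\chi_\T)\divG Jw+\int_\Sigma\gradG\chi_\T\cdot y+\int_\Sigma\chi_\T\divG v.
$$
Each term is $\lesssim\|\chi\|_{1/2}\|v\|_X$. For the last one, extend $\chi_\T$ boundedly to $H^{1/2}(\Gamma)$ and recall that $\divG v$ vanishes outside $\Sigma$.
\end{proof}

\section{Stability and Quasi-Orthogonality}

The meshes in this section are arbitrary shape regular meshes; bisection plays no role. We first construct the test function announced in \eqref{keyintro}.

\begin{lemma}[Test Function]\label{lem:test}
Let $\T$ be a mesh or $\infty$. For $v\in X_\T$ put $v^\sharp=w_\T-\curlG\varphi_\T\in X_\T$. Then $\|v^\sharp\|_X\lesssim\|v\|_X$, and there is a constant $C_*$ independent of $\T$ such that
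\begin{equation}\label{key}
|a(e,v^\sharp)-(e,v)_X|\le C_*\|e\|_X|v|_*\qquad\forall\, e\in X.
\end{equation}
\end{lemma}
\begin{proof}
We have $v^\sharp=2w_\T-v$ and $\divG v^\sharp=\divG v$. Thus the bound on $v^\sharp$ follows from \eqref{dreg1}. Moreover,
$$
a(e,v^\sharp)-(e,v)_X=\langle(V-V_0)\divG e,\divG v\rangle+\kappa^2\langle(V-V_0)e,v\rangle-2\kappa^2\langle Ve,w_\T\rangle.
$$
Estimate the first two terms by \eqref{smooth} and the third by \eqref{dreg1}.
\end{proof}

\begin{theorem}[Unconditional Stability]\label{th:stab}
For every mesh $\T$, and for $\T=\infty$,
\begin{equation}\label{infsup}
\|v\|_X\lesssim\sup_{0\ne z\in X_\T}\frac{|a(v,z)|}{\|z\|_X}\qquad\forall\, v\in X_\T.
\end{equation}
Problems \eqref{efie} and \eqref{galerkin} are uniquely solvable, and there is $C_0\ge1$ such that
\begin{equation}\label{cea}
\|u_{\T'}-u_\T\|_X\le C_0\inf_{v\in X_\T}\|u_{\T'}-v\|_X\qquad\text{whenever }\T\preceq\T'.
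\end{equation}
\end{theorem}
\begin{proof}
Take $e=v$ in \eqref{key}, and use Lemma~\ref{lem:rad} with $\epsilon=1/(4C_*)$ and Young's inequality:
$$
\|v\|_X^2\le|a(v,v^\sharp)|+C_*\|v\|_X|v|_*\le|a(v,v^\sharp)|+\tfrac12\|v\|_X^2+C|a(v,v)|.
$$
Both $v$ and $v^\sharp$ are admissible test functions of norm $\lesssim\|v\|_X$, so \eqref{infsup} follows. Since $a(v,z)=a(\bar z,\bar v)$ and the spaces are closed under conjugation, the adjoint inf-sup condition holds too. This gives unique solvability. Finally, $a(u_{\T'}-u_\T,z)=0$ for $z\in X_\T$. Applying \eqref{infsup} to $u_\T-v$ yields \eqref{cea}.
\end{proof}

\begin{lemma}[Quasi-Orthogonality]\label{lem:qo}
Let $\T\preceq\T'\preceq\T''$. Then
$$
\|u_{\T'}-u_\T\|_X^2\le\|u_{\T''}-u_\T\|_X^2-\|u_{\T''}-u_{\T'}\|_X^2+2C_*\|u_{\T''}-u_{\T'}\|_X\,|u_{\T'}-u_\T|_*.
$$
\end{lemma}
\begin{proof}
Put $e=u_{\T''}-u_{\T'}$ and $v=u_{\T'}-u_\T\in X_{\T'}$. Galerkin orthogonality gives $a(e,v^\sharp)=0$, so $|(e,v)_X|\le C_*\|e\|_X|v|_*$ by \eqref{key}. Now expand $\|e+v\|_X^2$.
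\end{proof}

The last term in Lemma~\ref{lem:qo} need not be small for consecutive meshes. It is small along a suitable subsequence, and the number of steps needed to find one is bounded.

\begin{lemma}[Bounded Gap]\label{lem:gap}
For every $\epsilon>0$ there is an integer $N$ with the following property. If $\T^0\preceq\dots\preceq\T^N\preceq\T^\infty$, where $\T^\infty$ is a mesh or $\infty$, and $u^j=u_{\T^j}$, then there are indices $0\le i<j\le N$ such that
$$
\|u^j-u^i\|_X\le\epsilon\|u^\infty-u^0\|_X.
$$
\end{lemma}
\begin{proof}
Let $e^j=u^\infty-u^j$. By \eqref{cea}, $\|e^j\|_X\le C_0\|e^0\|_X$. We may therefore assume $e^0\ne0$, and by scaling $\|e^0\|_X=1$. Choose an integer $L$ and $\tau>0$ with $C_0^2/L+2C_*C_0\tau\le\epsilon^2$. Cover the ball of radius $C_0$ in $X$ by $n_\tau$ sets of $|\cdot|_*$-diameter at most $\tau$, and let $N=n_\tau L$.

One of these sets contains $e^{i_0},\dots,e^{i_L}$ for some $i_0<\dots<i_L\le N$. Hence $|u^{i_r}-u^{i_{r-1}}|_*\le\tau$ for $1\le r\le L$. Summing Lemma~\ref{lem:qo} along this subsequence gives
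$$
\sum_{r=1}^L\|u^{i_r}-u^{i_{r-1}}\|_X^2\le C_0^2+2LC_*C_0\tau\le L\epsilon^2.
$$
At least one term of the sum is at most $\epsilon^2$.
\end{proof}

\section{A Posteriori Error Estimates}

From now on all meshes belong to $\TT$. For $v\in X_\T$ define
$$
g(v)=f+\kappa^2Vv\in H^1(\Gamma)^3,\qquad R(v)=n\times(g(v)\times n)+\gradG V\divG v\in L^2(\Gamma)^3.
$$
For $\mathcal U\subset\T$, the estimator of~\cite{NS} is
\begin{equation}\label{est}
\eta_\T(v,\mathcal U)^2=\sum_{K\in\mathcal U}h_K\Big(\|R(v)\|_K^2+\|\rotG g(v)\|_K^2\Big).
\end{equation}
We abbreviate $\eta_\T(\mathcal U)=\eta_\T(u_\T,\mathcal U)$ and $\eta_\T=\eta_\T(\T)$.

\subsection{Reliability}

For lowest order elements on closed surfaces, the global upper bound is due to~\cite{NS}. We need a localized version.

\begin{theorem}[Localized Upper Bound]\label{th:rel}
There is a constant $C_1$ such that
\begin{equation}\label{drel}
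\|u_{\T'}-u_\T\|_X\le C_1\eta_\T(\T\setminus\T')\qquad\text{whenever }\T\preceq\T'.
\end{equation}
In particular, $\|u-u_\T\|_X\le C_1\eta_\T$.
\end{theorem}
\begin{proof}
Let $v\in X_{\T'}$, and write $v-Pv=y+\curlG\psi$ as in Lemma~\ref{lem:loc}. The Galerkin equations and \eqref{ibp} give
\begin{align*}
a(u_{\T'}-u_\T,v)&=\langle f,v-Pv\rangle-a(u_\T,v-Pv)\\
&=\langle R(u_\T),y\rangle+\langle\rotG g(u_\T),\psi\rangle.
\end{align*}
Only the triangles of $\T\setminus\T'$ contribute. By Lemma~\ref{lem:loc} the right side is $\lesssim\eta_\T(\T\setminus\T')\|v\|_X$ in modulus. Now apply \eqref{infsup} on $\T'$.
\end{proof}

\subsection{Continuity and Reduction}

We use the local inverse estimate of~\cite{AFFKMP}: if $\psi$ is a piecewise polynomial of degree at most $p+1$ on $\T$, possibly discontinuous and extended by zero, then
\begin{equation}\label{inverse}
\|h_\T^{1/2}\gradG V_0\psi\|_\Sigma\lesssim\|\psi\|_{-1/2}.
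\end{equation}
By \eqref{smooth} the same is true for $V$.

\begin{lemma}[Continuity and Reduction]\label{lem:est}
There is a constant $C_2$ such that
\begin{equation}\label{cont}
|\eta_\T(v,\mathcal U)-\eta_\T(w,\mathcal U)|\le C_2\|v-w\|_X\qquad\forall\, v,w\in X_\T,\ \mathcal U\subset\T.
\end{equation}
Let $\T\preceq\T'$ be meshes and $v\in X_\T$. If the triangles of $\mathcal U'\subset\T'$ are proper descendants of triangles of $\mathcal U\subset\T$, then
\begin{equation}\label{red}
\eta_{\T'}(v,\mathcal U')^2\le2^{-1/2}\eta_\T(v,\mathcal U)^2.
\end{equation}
Finally, with $C_3=1+C_1C_2$,
\begin{equation}\label{mon}
\eta_{\T'}\le C_3\eta_\T.
\end{equation}
\end{lemma}
\begin{proof}
For \eqref{cont}, use the triangle inequality and apply \eqref{inverse} to $\divG(v-w)$ and to the three components of $v-w$. The functions $R(v)$ and $g(v)$ do not depend on the mesh, and one bisection multiplies $h_K$ by $2^{-1/2}$. This proves \eqref{red} and also $\eta_{\T'}(u_\T,\T')\le\eta_\T$. Combining the latter with \eqref{cont} on $\T'$ and \eqref{drel} gives \eqref{mon}.
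\end{proof}

\section{Convergence of ABEM}

We write $u_\ell=u_{\T_\ell}$ and $\eta_\ell=\eta_{\T_\ell}$.

\medskip
\noindent\rule{\linewidth}{0.4pt}

\noindent\textbf{Algorithm 1.} The input is the mesh $\T_0$ and parameters $0<\theta<1$ and $C_{\rm mark}\ge1$. For $\ell=0,1,2,\dots$ perform the following steps.
\begin{description}
\item[Step 1] Compute $u_\ell$ from \eqref{galerkin} on $\T_\ell$.
\item[Step 2] Evaluate the indicators \eqref{est} for $u_\ell$.
\item[Step 3] Select $\M_\ell\subset\T_\ell$ with
\begin{equation}\label{dorfler}
\eta_\ell(\M_\ell)^2\ge\theta\eta_\ell^2
\end{equation}
and with at most $C_{\rm mark}$ times the least cardinality of such a set.
\item[Step 4] Let $\T_{\ell+1}\in\TT$ be the coarsest refinement of $\T_\ell$ in which every triangle of $\M_\ell$ is bisected.
\end{description}
\noindent\rule{\linewidth}{0.4pt}
\medskip

Step 1 is always possible by Theorem~\ref{th:stab}. If $\eta_\ell=0$, then $u_\ell=u$ and the sequence is stationary from then on. We state the contraction argument in a general form, because it is used again in Section 6.

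\begin{lemma}[Contraction after a Bounded Number of Steps]\label{lem:contr}
Let $\T^0\preceq\T^1\preceq\dots\preceq\T^\infty$, where $\T^\infty$ is a mesh or $\infty$, and let $u^j=u_{\T^j}$. Suppose that $0<q<1$ and that numbers $\zeta_j\ge0$ satisfy
\begin{equation}\label{hyp}
\zeta_{j+1}\le q\zeta_j+C_2\|u^{j+1}-u^j\|_X,\qquad\|u^\infty-u^j\|_X\le C_1\zeta_j\qquad(j\ge0).
\end{equation}
Then there are $m\in\mathbb N$, $C_4\ge1$ and $\rho\in(0,1)$, depending on $q$ but not on the chain, such that
$$
\zeta_{\ell+m}\le\tfrac12\zeta_\ell,\qquad\zeta_{\ell+j}\le C_4\rho^j\zeta_\ell\qquad(\ell,j\ge0).
$$
\end{lemma}
\begin{proof}
Let $i\le r\le j$. By \eqref{cea}, $\|u^j-u^r\|_X\le C_0\|u^j-u^i\|_X$. Hence each increment between the indices $i$ and $j$ is at most $2C_0\|u^j-u^i\|_X$. Iterating the first inequality in \eqref{hyp} gives
\begin{equation}\label{block}
\zeta_j\le q^{j-i}\zeta_i+A\|u^j-u^i\|_X,\qquad A=\frac{2C_0C_2}{1-q}.
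\end{equation}
Also $\|u^j-u^i\|_X\le(1+C_0)\|u^\infty-u^i\|_X\le(1+C_0)C_1\zeta_i$. Therefore $\zeta_j\le A'\zeta_i$ for $i\le j$, with $A'=1+A(1+C_0)C_1$.

Choose an integer $b\ge1$ and $\epsilon>0$ with $A'(q^bA'+AC_1\epsilon)\le\frac12$. Let $N$ be given by Lemma~\ref{lem:gap}, and put $m=Nb$. Apply that lemma to $\T^\ell,\T^{\ell+b},\dots,\T^{\ell+m}$. It yields $\ell\le i<j\le\ell+m$ with $j-i\ge b$ and $\|u^j-u^i\|_X\le\epsilon C_1\zeta_\ell$. By \eqref{block},
$$
\zeta_{\ell+m}\le A'\zeta_j\le A'(q^bA'+AC_1\epsilon)\zeta_\ell\le\tfrac12\zeta_\ell.
$$
The second assertion follows with $\rho=2^{-1/m}$ and $C_4=2A'$.
\end{proof}

\begin{theorem}[Convergence]\label{th:conv}
For every initial mesh and every $\theta\in(0,1)$ there are $m\in\mathbb N$, $C_4\ge1$ and $\rho\in(0,1)$, independent of $f$, such that Algorithm 1 satisfies
$$
\eta_{\ell+m}\le\tfrac12\eta_\ell,\qquad C_1^{-1}\|u-u_{\ell+j}\|_X\le\eta_{\ell+j}\le C_4\rho^j\eta_\ell\qquad(\ell,j\ge0).
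$$
\end{theorem}
\begin{proof}
By \eqref{red} and \eqref{dorfler},
$$
\eta_{\T_{\ell+1}}(u_\ell,\T_{\ell+1})^2\le\eta_\ell^2-(1-2^{-1/2})\eta_\ell(\M_\ell)^2\le q^2\eta_\ell^2,\qquad q^2=1-(1-2^{-1/2})\theta.
$$
With \eqref{cont} and Theorem~\ref{th:rel}, this verifies \eqref{hyp} for $\T^j=\T_j$, $\zeta_j=\eta_j$ and $\T^\infty=\infty$.
\end{proof}

\begin{remark}\rm
The number $m$ appears only in the analysis. The proof does not use the bound on $\#\M_\ell$, and it does not require the largest mesh size to tend to zero.
\end{remark}

\section{Optimality of ABEM}

We begin with the analogue of the lower diamond estimate of~\cite{DKS}.

\begin{lemma}[Common Coarsening]\label{lem:diamond}
There is a constant $C_5$ such that
$$
\eta_{\T\wedge\T^\circ}\le C_5(\eta_\T+\eta_{\T^\circ})\qquad\forall\,\T,\T^\circ\in\TT.
$$
\end{lemma}
\begin{proof}
Let $\mathcal S=\T\wedge\T^\circ$ and $\T'=\T\vee\T^\circ$. Apply Lemma~\ref{lem:loc} to $d=u_{\T^\circ}-u_\T\in X_{\T'}$, and put $v=u_\T+Pd\in X_\T$. Then $v=u_{\T^\circ}$ on every triangle of $\T\cap\T'$.

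We claim that $v\in X_{\mathcal S}$. Since $v$ is conforming, it suffices to show that $v|_K\in RT_p(K)$ for $K\in\mathcal S$. This is clear if $K\in\T$. Otherwise $K\in\T^\circ$, and all triangles of $\T$ contained in $K$ belong to $\T\cap\T'$. In that case $v|_K=u_{\T^\circ}|_K\in RT_p(K)$.

By \eqref{cea}, the bound on $Pd$ and Theorem~\ref{th:rel},
$$
\|u-u_{\mathcal S}\|_X\lesssim\|u-v\|_X\lesssim\|u-u_\T\|_X+\|d\|_X\lesssim\eta_\T+\eta_{\T^\circ}.
$$
Since $u_{\mathcal S}\in X_\T$, inequality \eqref{cont} on $\T$ gives
$$
\eta_{\mathcal S}(\mathcal S\cap\T)=\eta_\T(u_{\mathcal S},\mathcal S\cap\T)\le\eta_\T+C_2\|u_\T-u_{\mathcal S}\|_X\lesssim\eta_\T+\eta_{\T^\circ}.
$$
The same bound holds for $\eta_{\mathcal S}(\mathcal S\cap\T^\circ)$, and these two sets cover $\mathcal S$.
\end{proof}

\subsection{Optimal Rates for Every Marking Parameter}

\begin{lemma}[Concentration]\label{lem:conc}
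For every $\theta\in(0,1)$ there is a constant $C_\theta$ with the following property. If $\T,\T^\circ\in\TT$ and $\eta_{\T^\circ}\le\eta_\T$, then there is $\mathcal C\subset\T$ with
$$
\eta_\T(\mathcal C)^2\ge\theta\eta_\T^2,\qquad\#\mathcal C\le C_\theta\#\T^\circ.
$$
\end{lemma}
\begin{proof}
Let $\mathcal U^j$ be the $j$-th uniform refinement of $\T^\circ$, with $\mathcal U^0=\T^\circ$, and set
$$
\mathcal S^j=\T\wedge\mathcal U^j,\qquad\mathcal F^j=\mathcal S^j\setminus\T,\qquad\zeta_j=\eta_{\mathcal S^j}(\mathcal F^j).
$$
Then $\mathcal S^0\preceq\mathcal S^1\preceq\dots\preceq\T$. A triangle of $\mathcal F^j$ belongs to $\mathcal U^j$ and is bisected in $\T$, so it is bisected in $\mathcal S^{j+1}$. The triangles of $\mathcal S^j\cap\T$ are never bisected in this chain. Hence $\mathcal F^{j+1}$ consists of proper descendants of triangles of $\mathcal F^j$. By \eqref{red}, \eqref{cont} and \eqref{drel}, the hypotheses \eqref{hyp} hold for the chain $(\mathcal S^j)$ with $q=2^{-1/4}$ and $\T^\infty=\T$. Lemmas~\ref{lem:contr} and~\ref{lem:diamond} give
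$$
\zeta_j\lesssim\rho^j\zeta_0\le\rho^j\eta_{\T\wedge\T^\circ}\le2C_5\rho^j\eta_\T
$$
with a fixed $\rho<1$.

The triangles of $\T\setminus\mathcal S^j$ are proper descendants of those of $\mathcal F^j$. Using \eqref{red}, \eqref{cont} and \eqref{drel} once more, we find
$$
\eta_\T(\T\setminus\mathcal S^j)\le\zeta_j+C_2\|u_\T-u_{\mathcal S^j}\|_X\le C_3\zeta_j\lesssim\rho^j\eta_\T.
$$
Choose $j$, depending on $\theta$ but not on the meshes, so that $\eta_\T(\T\setminus\mathcal S^j)^2\le(1-\theta)\eta_\T^2$. Then $\mathcal C=\T\cap\mathcal S^j$ carries the required fraction, and $\#\mathcal C\le\#\mathcal U^j=4^j\#\T^\circ$.
\end{proof}

For $s>0$ define
$$
\|u\|_{\mathbb A_s}=\sup_{N\ge\#\T_0}N^s\min\{\eta_\T:\T\in\TT,\ \#\T\le N\}.
$$

\begin{theorem}[Rate Optimality]\label{th:rate}
For every initial mesh, every $\theta\in(0,1)$ and every $s>0$, Algorithm 1 satisfies
$$
C_1^{-1}\|u-u_\ell\|_X\le\eta_\ell\lesssim\|u\|_{\mathbb A_s}\Big(\sum_{j=0}^\ell\#\T_j\Big)^{-s}\qquad(\ell\ge0).
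$$
\end{theorem}
\begin{proof}
We may assume that $\|u\|_{\mathbb A_s}<\infty$ and $\eta_\ell>0$. For $j\le\ell$ put $N_j=(\|u\|_{\mathbb A_s}/\eta_j)^{1/s}$. By \eqref{mon}, $\eta_j\le C_3\eta_0\le C_3\|u\|_{\mathbb A_s}(\#\T_0)^{-s}$, so $\#\T_0\lesssim N_j$. The definition of $\|u\|_{\mathbb A_s}$ provides $\T^\circ\in\TT$ with $\eta_{\T^\circ}\le\eta_j$ and $\#\T^\circ\le\max\{\#\T_0,\lceil N_j\rceil\}\lesssim N_j$. Lemma~\ref{lem:conc} and Step 3 then give $\#\M_j\lesssim N_j$.

By Theorem~\ref{th:conv}, $N_i\lesssim\rho^{(j-i)/s}N_j$ for $i\le j\le\ell$. Thus \eqref{closure} yields
$$
\#\T_j\lesssim\#\T_0+\sum_{i<j}N_i\lesssim N_j,\qquad\sum_{j\le\ell}\#\T_j\lesssim N_\ell.
$$
The last inequality is the assertion.
\end{proof}

\subsection{Instance Optimality}

For small $\theta$, each adaptive mesh can be compared with every mesh of proportionally smaller size.

\begin{theorem}[Instance Optimality]\label{th:inst}
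Let $0<\theta\le(2C_3)^{-2}$. There is a constant $C_6$, independent of $f$, such that for all $\ell\ge0$ and $\T\in\TT$,
$$
C_6(\#\T-\#\T_0)\le\#\T_\ell-\#\T_0\quad\Longrightarrow\quad\eta_\ell\le C_6\eta_\T.
$$
\end{theorem}
\begin{proof}
With $C_4$ and $\rho$ from Theorem~\ref{th:conv}, choose an integer $r\ge1$ and $0<c\le1/C_3$ such that $C_5(C_4\rho^r+cC_3^2)\le\frac12$. Suppose that $\eta_\T<c\eta_\ell$. For $j<\ell$ consider
$$
\T^*=\T_{j+r}\wedge(\T_j\vee\T)\succeq\T_j.
$$
By \eqref{mon}, $\eta_{\T_j\vee\T}\le C_3\eta_\T\le cC_3^2\eta_j$. Lemma~\ref{lem:diamond} and Theorem~\ref{th:conv} therefore give $\eta_{\T^*}\le\frac12\eta_j$.

We now use the comparison argument of~\cite{Stevenson07,CKNS}. Let $\mathcal R=\T_j\setminus\T^*$. By \eqref{cont} and \eqref{drel},
$$
\eta_j\le\eta_j(\mathcal R)+\eta_j(\T_j\cap\T^*)\le C_3\eta_j(\mathcal R)+\eta_{\T^*}.
$$
So $\eta_j(\mathcal R)\ge\eta_j/(2C_3)$, and $\mathcal R$ satisfies \eqref{dorfler}. Since $\mathcal R\subset B(\T^*)\setminus B(\T_j)$, it follows that
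$$
\#\M_j\le C_{\rm mark}\,\#\Big(B(\T)\cap\big(B(\T_{j+r})\setminus B(\T_j)\big)\Big).
$$
A given triangle lies in $B(\T_{j+r})\setminus B(\T_j)$ for at most $r$ values of $j$. Summing over $j<\ell$ and using \eqref{closure}, we obtain
$$
\#\T_\ell-\#\T_0\le C_{\rm cl}C_{\rm mark}\,r\,(\#\T-\#\T_0).
$$
Moreover $\T\ne\T_0$, because $\eta_\T<cC_3\eta_0\le\eta_0$. Let $C_6=\max\{1/c,\,1+C_{\rm cl}C_{\rm mark}r\}$. We have shown that $C_6\eta_\T<\eta_\ell$ implies $\#\T_\ell-\#\T_0<C_6(\#\T-\#\T_0)$, which is the contrapositive of the claim.
\end{proof}

\begin{remark}\label{re:class}\rm
The benchmark in Theorems~\ref{th:rate} and~\ref{th:inst} can be described without the Galerkin solution. By \eqref{cea}, \eqref{drel} and \eqref{cont},
$$
\eta_\T\lesssim\inf_{v\in X_\T}\big(\|u-v\|_X+\eta_\T(v,\T)\big)\lesssim\eta_\T.
$$
We do not claim that the second term in the infimum can be omitted. We also leave open whether Theorem~\ref{th:inst} holds for all $\theta<1$.
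\end{remark}

\section{Examples}

We take $p=0$, so that $X_\T$ is spanned by the functions of Rao, Wilton, and Glisson~\cite{RWG}. Let $f$ be the trace of a smooth incident field $E^{\rm inc}$. The computed total fields are
$$
E_\ell=E^{\rm inc}+\kappa^2Su_\ell+\nabla S\divG u_\ell,\qquad H_\ell=(i\kappa)^{-1}\curl E_\ell,
$$
and \eqref{est} becomes
$$
\eta_\ell^2=\sum_{K\in\T_\ell}h_K\Big(\|E_\ell\times n\|_K^2+\kappa^2\|H_\ell\cdot n\|_K^2\Big).
$$
The estimator thus measures the violation of the two boundary conditions $E\times n=0$ and $H\cdot n=0$ of a perfect conductor.

\subsection{Closed Conductors}

Let $\Sigma=\partial\Omega$, where $\Omega$ may be nonconvex and may have handles, and let $\kappa$ satisfy ({\bf A}). By Theorem~\ref{th:stab} the Galerkin matrix is invertible on every mesh, even one that does not resolve the wavelength. Algorithm 1 converges linearly and at the optimal rate from that mesh. No harmonic fields have to be computed, since Lemmas~\ref{lem:reg} and~\ref{lem:dreg} hold in any topology.

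\subsection{Screens}

Let $\Sigma$ be a polygonal plate, possibly with holes, or an open polyhedral cavity, contained in the boundary of some $\Omega$ as in Section 2. Assumption ({\bf A}) is then void, and all results hold for every $\kappa>0$. The polyhedron $\Omega$ enters only the proofs. For instance, for a square plate one may start from two triangles and take $\theta=\frac12$. Whenever $\|u\|_{\mathbb A_s}<\infty$, Theorem~\ref{th:rate} gives
$$
\|u-u_\ell\|_X\lesssim\|u\|_{\mathbb A_s}(\#\T_\ell)^{-s}.
$$

\end{document}
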